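\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.12in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Euc}{\mathrm{Euc}}
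\newcommand{\eps}{\varepsilon}

\title[Curvature bounds and quotient singularities]
{Curvature bounds and quotient singularities for K\"ahler metrics on normal spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C55; Secondary 32Q20, 32S05, 32U05}
\keywords{Singular K\"ahler metrics, bounded curvature, quotient singularities, cone singularities, holomorphic connections}

\begin{document}

\begin{abstract}
We prove that a normal complex space has only quotient singularities if its regular locus carries a K\"ahler metric with bounded potentials and bounded curvature. When the Ricci form also has bounded potentials, a one-sided bound on the bisectional curvature is enough. In particular, a singular K\"ahler--Einstein metric has locally bounded curvature exactly at the orbifold points. Along a divisor, a K\"ahler current with bounded potentials and bounded curvature is automatically a cone metric.
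\end{abstract}

\maketitle

\section{Introduction}

Many K\"ahler metrics of geometric interest are smooth only outside an analytic set, across which they have bounded potentials. Examples are metrics with cone singularities along divisors \cite{JMR,GP} and singular K\"ahler--Einstein metrics on normal varieties \cite{EGZ}. One would like to know which singularities are compatible with a curvature bound. This matters already for reference metrics, since the classical second order estimates for the Monge--Amp\`ere equation depend on such a bound.

For cone metrics along a smooth divisor \(D\), the question was studied by Arezzo--Della Vedova--La Nave \cite{ADVLN}. Following a suggestion of Donaldson, de Borbon \cite{dBgrowth} proved that if the angle lies in \((\pi,2\pi)\), the potential has a suitable expansion and the curvature is bounded, then the sequence
\begin{equation}\label{eq:normal-sequence}
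 0\longrightarrow TD\longrightarrow TX|_D\longrightarrow N_D\longrightarrow0
\end{equation}
splits holomorphically. One-sided bounds are always available. The standard reference metric has bisectional curvature bounded above (Li--Rubinstein, in the appendix of \cite{JMR}), and Guenancia--P\u aun \cite{GP} found a weak lower bound that holds for normal crossing divisors.

In all of this work the ambient space is smooth and the metric is conical by assumption. On singular spaces, the closest result we know concerns the flat case: a log terminal singularity whose regular locus has flat tangent bundle is a quotient singularity; see \cite{GKP} and \cite[Theorem~5.2]{CGGN}. In Riemannian geometry there are removability theorems for isolated singularities, under hypotheses on the volume or the topology near the point \cite{BKN,SY}. There is also a curvature criterion for an orbit space to be an orbifold \cite{LT}.

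Here we treat arbitrary normal spaces, and assume nothing about the singularities or the asymptotics of the metric. Our main result is the following: \emph{if the regular locus of a normal complex space carries a K\"ahler metric with bounded potentials and bounded curvature, then the space has only quotient singularities and the metric is a \(C^{1,\alpha}\) orbifold metric.} If the Ricci form has bounded potentials, then a one-sided bound on the bisectional curvature, even in the weak form of \cite{GP}, already forces quotient singularities. So the reference metrics of \cite{JMR,GP} have no analogue at any other singularity. We also show that, for K\"ahler currents with bounded potentials, cone singularities are the only divisorial singularities that bounded curvature allows.

\subsection*{Outline}

In Section~\ref{sec:tame} we define tame metrics (Definition~\ref{def:tame}), a class which covers all the curvature conditions above. A tame metric has a constant cone angle along each divisor (Proposition~\ref{prop:cone}), and these angles determine it up to uniform equivalence (Proposition~\ref{prop:unique}). In Section~\ref{sec:normal} we correct the Levi-Civita connection to a holomorphic one (Proposition~\ref{prop:connection}). The key step is that the normal coordinates of this connection extend to balls whose radius does not shrink at the singular set (Proposition~\ref{prop:charts}). In Section~\ref{sec:quotient} a limit of these coordinates gives an orbifold chart (Theorem~\ref{thm:main}). We deduce a characterization of quotient singularities (Corollary~\ref{cor:characterization}), the statement on K\"ahler--Einstein metrics (Corollary~\ref{cor:KE}) and a singular Frankel theorem (Corollary~\ref{cor:frankel}). Proposition~\ref{prop:splitting} returns to \eqref{eq:normal-sequence}.

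\section{Tame metrics and cone angles}\label{sec:tame}

\subsection{Tame metrics}

Let \(X\) be a connected normal complex space of dimension \(n\), and let \(Z\neq X\) be a closed analytic subset containing the singular locus. For \(U\subset X\) open, set \(U^\circ=U\setminus Z\). Let \(g\) be a smooth K\"ahler metric on \(X^\circ\), with K\"ahler form \(\omega\), and let \(T\) be the holomorphic tangent bundle of \(X^\circ\). The bisectional curvature \(R(u,\bar u,v,\bar v)\) is taken to be positive on projective space. We write \(g\sim g'\) for uniform equivalence, and psh for plurisubharmonic.

The word \emph{locally} refers to neighbourhoods in \(X\), including those of points of \(Z\). We say that \(g\) has \emph{bounded potentials} if locally \(\omega=\ddb\varphi\) on \(U^\circ\) with \(\varphi\) bounded. It has \emph{bounded Ricci potentials} if locally \(\Ric=\ddb h\) on \(U^\circ\) with \(h\) bounded.

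\begin{definition}[Tame metrics]\label{def:tame}
The metric \(g\) is \emph{tame} if the following two conditions hold.
\begin{enumerate}
\item[(T1)] Every point of \(X\) has a neighbourhood \(U\) and a bounded smooth function \(\psi\) on \(U^\circ\) such that \(\theta=\ddb\psi\) satisfies
\begin{equation}\label{eq:tame}
 \omega\le\theta,
 \qquad
 |R(u,\bar u,v,\bar v)|\le|u|_\theta^2\,|v|_g^2
 \quad\text{for all }u,v\in T.
\end{equation}
\item[(T2)] There is an analytic set \(S_0\subset Z\), containing the singular locus and of codimension at least two in \(X\), such that \(g\) dominates a smooth Hermitian metric near each point of \(X\setminus S_0\).
\end{enumerate}
\end{definition}

Condition (T2) is empty when \(Z\) has codimension at least two, and it holds for K\"ahler currents. Its role is to exclude degenerations along divisors, such as cone angles larger than \(2\pi\).

\begin{proposition}\label{prop:criteria}
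Suppose that \(g\) has bounded potentials. Then \textup{(T1)} holds in each of the following cases.
\begin{enumerate}
\item[(a)] The curvature of \(g\) is locally bounded.
\item[(b)] The metric has bounded Ricci potentials and, locally and for one choice of sign,
\begin{equation}\label{eq:one-sided}
 \pm R(u,\bar u,v,\bar v)\ge-|u|_\eta^2\,|v|_g^2,
\end{equation}
where \(\eta=\ddb\chi\ge0\) and \(\chi\) is smooth and bounded on \(U^\circ\).
\end{enumerate}
\end{proposition}

The choice \(\eta=K\omega\) in \eqref{eq:one-sided} is an ordinary one-sided bound on the bisectional curvature. The general form is the one used in \cite{GP}.

\begin{proof}
In case (a), take for \(\psi\) a large multiple of \(\varphi\). In case (b), fix \(u\). The Hermitian form \(v\mapsto\pm R(u,\bar u,v,\bar v)+|u|^2_\eta|v|_g^2\) is nonnegative, so its eigenvalues are at most its trace \(\pm\Ric(u,\bar u)+n|u|^2_\eta\). Hence \(\psi=\pm h+(n+1)\chi+\varphi\) satisfies \eqref{eq:tame}.
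\end{proof}

From now on \(g\) is tame. Enlarging \(Z\) preserves tameness. So, near a given point \(x\in X\), we may work in a neighbourhood \(U\) with these properties:
\begin{itemize}
\item \(U\) is a connected closed analytic subset of a ball \(\mathbb B\subset\C^N\) centred at \(x\);
\item \(U\) is relatively compact in a neighbourhood on which \eqref{eq:tame} holds;
\item \(Z\cap U\) is the zero set of one holomorphic function.
\end{itemize}
Then \(U^\circ\) is a Stein manifold. The pullback of \(\psi\) to a resolution extends to a bounded psh function, so the Chern--Levine--Nirenberg inequality \cite[III.3]{DemBook} gives
\begin{equation}\label{eq:mass}
 \int_{U^\circ}\omega^n\le\int_{U^\circ}\theta\wedge\omega^{n-1}\le\int_{U^\circ}\theta^n<\infty.
\end{equation}
Let \(S\) be the union of \(S_0\) and the singular locus of \(Z\cap U\); it has codimension at least two. We call the points of \(Z\setminus S\) \emph{general}. Near a general point there are coordinates \((z^1,\dots,z^n)=(z,y^2,\dots,y^n)\) with \(Z=\{z=0\}\). The index \(a\) runs over the \(y\)-directions.

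A \emph{tensor bundle of order \(k\)} is a tensor product of \(k\) factors equal to \(T\) or \(T^*\), possibly with symmetries imposed. We give it the metric induced by \(g\). By \eqref{eq:tame} and polarization, its curvature satisfies, in operator norm,
\begin{equation}\label{eq:tensor-curvature}
 |\Theta(u,\bar u)|\le k|u|_\theta^2,
 \qquad
 |\Theta(u,\bar u')|\le2k|u|_\theta|u'|_\theta.
\end{equation}
Consequently, if \(\tau\) is a holomorphic section, then
\begin{equation}\label{eq:psh}
 \log|\tau|^2+k\psi\quad\text{is psh on }U^\circ.
\end{equation}

\begin{lemma}[Maximum principle]\label{lem:max}
There are a neighbourhood \(V\Subset U\) of \(x\) and a compact set \(\Sigma\subset U^\circ\) with the following property. If \(u\) is psh on \(U^\circ\) and bounded above near each general point, then \(\sup_{V^\circ}u\le\sup_\Sigma u\).
\end{lemma}

\begin{proof}
By local parametrization, there is a finite proper map \(\pi\) from a neighbourhood \(U_1\subset U\) of \(x\) onto a polydisc \(P\subset\C^n\), with \(\pi(x)=0\), which is a covering outside a hypersurface \(H\supset\pi(Z\cap U_1)\). After a linear change of coordinates, there is a polydisc \(P'\times\{|t|<r\}\Subset P\) centred at \(0\) such that \(\overline{P'}\times\{|t|=r\}\) misses \(H\). Let \(V\) and \(\Sigma\) be the preimages of these two sets.

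Let \(\hat u\) be the maximum of \(u\) over the fibres of \(\pi\). It is psh on \(P\setminus H\), and bounded above near each point of \(P\setminus\pi(S)\). Since \(\dim\pi(S)\le n-2\), for almost every \(b\in P'\) the disc \(\{b\}\times\{|t|\le r\}\) misses \(\pi(S)\). This disc meets \(H\) in a finite set, so \(\hat u\) extends subharmonically to it and is bounded there by \(\sup_\Sigma u\). Thus \(u\le\sup_\Sigma u\) almost everywhere on \(V^\circ\), and hence everywhere on \(V^\circ\).
\end{proof}

\subsection{Cone angles}

\begin{proposition}[Automatic cone singularities]\label{prop:cone}
To each irreducible component \(D_i\) of \(Z\) of codimension one there corresponds a number \(\beta_i\in(0,1]\) such that, near every general point of \(D_i\),
\begin{equation}\label{eq:cone}
 g\sim g_{\beta_i}=|z|^{2\beta_i-2}|dz|^2+\sum_a|dy^a|^2.
\end{equation}
\end{proposition}

\begin{proof}
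We work in a small polydisc about a general point, shrinking it as needed.

Consider a disc in \(\{z\ne0\}\) along which only \(y^a\) varies. On it, \(g_{a\bar a}e^\psi\) is subharmonic by \eqref{eq:psh}. Also \(g_{a\bar a}\le\psi_{a\bar a}\), and the integral of \(\psi_{a\bar a}\) over a smaller disc is at most \(C\sup|\psi|\). The mean value inequality gives
\begin{equation}\label{eq:tangential}
 g_{a\bar a}\le C.
\end{equation}

Next, \(-n\theta\le\Ric\le n\theta\), so the function \(v=n\psi-\log\det g\) satisfies \(0\le\ddb v\le2n\theta\) on \(\{z\neq0\}\). It is bounded above by (T2). Hence \(v\) and \(\psi\) extend to psh functions on the polydisc. By Siu's decomposition \cite[III.8]{DemBook},
\[
 v=c\log|z|^2+v_1,
\]
where \(c\ge0\) is constant, \(v_1\) is psh, and \(\ddb v_1\) has no mass on \(\{z=0\}\). It follows that \(\ddb(2n\psi-v_1)\ge0\) as currents. Both \(v_1\) and \(2n\psi-v_1\) are therefore bounded above, so \(v_1\) is bounded. With \(\beta=1-c\) we obtain
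\begin{equation}\label{eq:det}
 \det g\sim|z|^{2\beta-2},
\end{equation}
and \(\beta>0\) by \eqref{eq:mass}.

By Cramer's rule, \eqref{eq:tangential} and \eqref{eq:det} give \(|dz|_g^2\le C|z|^{2-2\beta}\), while \(|dy^a|_g\le C\) by (T2). Hence \(g\ge C^{-1}g_\beta\). The two metrics have comparable determinants, so \(g\sim g_\beta\). Finally, \(\beta\) is locally constant on the set of general points of \(D_i\), which is connected.
\end{proof}

We call \(2\pi\beta_i\) the \emph{cone angle} of \(g\) along \(D_i\), and set \(\Delta_g=\sum_i(1-\beta_i)D_i\). Divisors added when enlarging \(Z\) have angle \(2\pi\) and do not appear in \(\Delta_g\).

\begin{proposition}\label{prop:unique}
\leavevmode
\begin{enumerate}
\item[(i)] If \(g\) and \(g'\) are tame and \(\Delta_g=\Delta_{g'}\), then \(g\sim g'\) near every point of \(X\).
\item[(ii)] Near a smooth point of \(X\) at which \(\Delta_g=\sum_i(1-\beta_i)\{z^i=0\}\) has normal crossings, \(g\sim\sum_i|z^i|^{2\beta_i-2}|dz^i|^2\).
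\item[(iii)] If \(K_X+\Delta_g\) is \(\mathbb R\)-Cartier, then the pair \((X,\Delta_g)\) is klt.
\end{enumerate}
\end{proposition}

\begin{proof}
The identity is a holomorphic section of \(\operatorname{Hom}((T,g),(T,g'))\). As in \eqref{eq:psh}, the function \(\log\tr_gg'+\psi+\psi'\) is psh. It is bounded near general points by Proposition~\ref{prop:cone}, so it is bounded above near \(x\) by Lemma~\ref{lem:max}. Exchanging \(g\) and \(g'\) proves (i). Part (ii) follows because the flat model is tame.

In (iii), there is locally a volume form \(\mu\) on \(U^\circ\) with zero Ricci form and with density comparable to \(|z|^{2\beta_i-2}\) at general points. The pair is klt if and only if \(\mu\) has locally finite mass. Lemma~\ref{lem:max}, applied to \(n\psi+\log(\mu/\omega^n)\), gives \(\mu\le C\omega^n\) near \(x\). Now use \eqref{eq:mass}.
\end{proof}

\section{Holomorphic connection and uniform normal coordinates}\label{sec:normal}

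In this section we keep \(x\), \(U\), \(V\) and \(\Sigma\) as above, and assume that
\begin{equation}\label{eq:standard}
 \beta_i=1/m_i,\quad m_i\in\{1,2,3,\dots\},
 \qquad\text{for every }D_i\text{ meeting }U.
\end{equation}
This holds in particular if the original set \(Z\) has codimension at least two.

Near a general point of \(D_i\), put \(z=\zeta^{m_i}\) and call \((\zeta,y)\) a \emph{uniformizing chart}. By \eqref{eq:cone}, we have \(g\sim g_\Euc\) in such a chart. Write \(\|\tau\|^2=\int_{U^\circ}|\tau|^2\omega^n\). A holomorphic tensor field with \(\|\tau\|<\infty\) extends holomorphically in every uniformizing chart.

\subsection{The holomorphic connection}

\begin{lemma}[Solving \(\bar\partial\) for tensors]\label{lem:hormander}
There is a constant \(C\), depending only on \(n\) and \(\osc\psi\), with the following property. Let \(E\) be a tensor bundle of order \(k\), let \(\Phi\) be psh on \(U^\circ\), and let \(\alpha\) be a smooth \(\bar\partial\)-closed \(E\)-valued \((0,1)\)-form. Then there is a smooth section \(\sigma\) of \(E\) with \(\bar\partial\sigma=\alpha\) and
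\[
 \int_{U^\circ}|\sigma|^2e^{-\Phi}\omega^n
 \le C^{k+1}\int_{U^\circ}|\alpha|_\theta^2\,e^{-\Phi}\omega^n,
\]
provided the right side is finite. Here \(|\alpha|_\theta\) uses \(\theta\) on the form part and \(g\) on \(E\).
\end{lemma}

\begin{proof}
We use the H\"ormander--Demailly theorem \cite[Th\'eor\`emes~4.1 and~5.1]{Dem82}. It applies on a Stein manifold with any K\"ahler form \(\theta\), to a bundle whose curvature is at least \(\theta\otimes\mathrm{Id}\) in the sense of Nakano. It solves \(\bar\partial\sigma=\alpha\) for closed \((n,1)\)-forms \(\alpha\), with \(\int|\sigma|^2e^{-\Phi}\theta^n\le\int|\alpha|^2e^{-\Phi}\theta^n\).

Regard \(\alpha\) as an \((n,1)\)-form with values in \(E\otimes\det T\), which has order \(k+n\). By \eqref{eq:tensor-curvature}, the Nakano curvature of this bundle is at least \(-2n(k+n)\theta\). So the theorem applies once its metric is multiplied by \(e^{-c\psi}\), where \(c=2n(k+n)+1\). With this metric, the two integrands are the same constant multiple of \(|\sigma|^2e^{-c\psi-\Phi}\omega^n\) and \(|\alpha|_\theta^2e^{-c\psi-\Phi}\omega^n\). Removing the weight \(e^{-c\psi}\) costs a factor \(e^{c\osc\psi}\le C^{k+1}\).
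\end{proof}

\begin{lemma}[Christoffel symbols]\label{lem:christoffel}
Suppose that \(X\) is a ball in \(\C^n\) and that \(g\sim g_\Euc\) on \(X^\circ\). Then the Christoffel symbols \(\Gamma\) of \(g\) lie in \(L^2_\loc(X)\). If the curvature is bounded, then \(g\) extends to a metric of class \(W^{2,p}_\loc\) for all \(p<\infty\).
\end{lemma}

\begin{proof}
For a coordinate vector field \(e\) we have
\begin{equation}\label{eq:bochner}
 \partial_j\partial_{\bar j}|e|^2=|\nabla_je|^2-R(\partial_j,\partial_{\bar j},e,\bar e).
\end{equation}
Thus, for large \(C\), the function \(|e|^2+C\psi\) is bounded and psh, and its Laplacian dominates \(\sum_j|\nabla_je|^2\). It extends across \(Z\) as a psh function, so its Laplacian has locally finite mass. Hence \(\Gamma\in L^2_\loc\).

If the curvature is bounded, then so is \(\bar\partial\Gamma\) on \(X^\circ\). A \(\bar\partial\)-equation with solution in \(L^2_\loc\) and right side in \(L^1_\loc\) extends across analytic sets \cite[VIII.7.3]{DemBook}. Elliptic regularity then gives \(\Gamma\in W^{1,p}_\loc\). The equation \(\partial_ig_{j\bar l}=\Gamma^k_{ij}g_{k\bar l}\) extends for the same reason, and gives \(g\in W^{2,p}_\loc\).
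\end{proof}

\begin{proposition}\label{prop:connection}
There is a torsion-free holomorphic connection \(\nabla^0\) on \(T\) over \(U^\circ\) which extends holomorphically in every uniformizing chart.
\end{proposition}

\begin{proof}
The local forms \(\bar\partial\Gamma\) define a closed \((0,1)\)-form \(\alpha\) with values in \(\Sym^2T^*\otimes T\). Up to sign, it is the curvature of \(g\). In \(|\alpha|_\theta\), one of the two form indices of the curvature is measured with \(\theta\) and the other with \(g\). Hence \eqref{eq:tensor-curvature} gives \(|\alpha|_\theta^2\le C\tr_\omega\theta\), which is integrable by \eqref{eq:mass}.

Lemma~\ref{lem:hormander} provides a section \(A\) with \(\bar\partial A=\alpha\) and \(\|A\|<\infty\). The connection \(\nabla^0=\nabla-A\) has symmetric holomorphic Christoffel symbols \(\Gamma-A\). In a uniformizing chart they lie in \(L^2_\loc\) by Lemma~\ref{lem:christoffel}, so they extend.
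\end{proof}

\subsection{Uniform normal coordinates}

For \(p\in U^\circ\), the complex geodesics of \(\nabla^0\) define a germ of biholomorphism
\[
 \exp_p\colon(T_p,0)\longrightarrow(U^\circ,p),
\]
which depends holomorphically on \(p\). We regard \(g_p\) as a flat metric on \(T_p\).

\begin{proposition}[Uniform normal coordinates]\label{prop:charts}
There are constants \(\delta,\Lambda>0\) and a compact set \(K\subset U\) with the following property. For every \(p\in V^\circ\), the germ \(\exp_p\) extends to a holomorphic map
\[
 F_p\colon B_p=\{w\in T_p:|w|<\delta\}\longrightarrow U
\]
with image in \(K\), and
\begin{equation}\label{eq:bilipschitz}
 \Lambda^{-1}g_p\le F_p^*g\le\Lambda g_p
 \qquad\text{on }B_p\setminus F_p^{-1}(Z).
\end{equation}
\end{proposition}

The image of \(F_p\) is allowed to meet \(Z\). The idea is that the Taylor coefficients of a tensor in normal coordinates are themselves holomorphic tensors, so the maximum principle applies to all of them at once.

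\begin{proof}
\emph{Step 1: Taylor coefficients.}
Let \(\tau\) be a holomorphic section of a tensor bundle \(E\) of order \(k\ge0\), with \(\|\tau\|<\infty\). Since \(T_p\) is a vector space, \(\exp_p^*\tau\) is a germ of a holomorphic function with values in \(E_p\). Write
\begin{equation}\label{eq:taylor}
 (\exp_p^*\tau)(w)=\sum_{j\ge0}\tau_j(p)(w,\dots,w).
\end{equation}
Each \(\tau_j\) is a holomorphic section of \(\Sym^jT^*\otimes E\) over \(U^\circ\). In a uniformizing chart both \(\tau\) and \(\nabla^0\) extend holomorphically, and therefore so does \(\tau_j\). In particular \(|\tau_j|\) is bounded near each general point.

Since \(\Sigma\subset U^\circ\) is compact, there is \(r>0\) such that, for all \(p\in\Sigma\), the map \(\exp_p\) embeds \(\{|w|<r\}\) in \(U^\circ\) with \(\frac12g_p\le\exp_p^*g\le2g_p\). The mean value inequality and Cauchy's estimates give \(|\tau_j|\le C^{j+k+1}\|\tau\|\) on \(\Sigma\). Now apply Lemma~\ref{lem:max} to the psh function \(\log|\tau_j|^2+(j+k)\psi\). Because \(\psi\) is bounded, we obtain
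\begin{equation}\label{eq:coefficients}
 |\tau_j|\le C_1^{\,j+k+1}\|\tau\|\qquad\text{on }V^\circ,
\end{equation}
with \(C_1\ge1\) independent of \(j\), \(k\) and \(\tau\). So, for \(p\in V^\circ\) and \(\delta\le1/(2C_1)\), the series \eqref{eq:taylor} converges on \(B_p\). Its sum \(\tilde\tau_p\) satisfies
\begin{equation}\label{eq:lift}
 |\tilde\tau_p|_{g_p}\le2C_1^{k+1}\|\tau\|.
\end{equation}

\emph{Step 2: the map \(F_p\).}
The coordinate functions of \(\C^N\) have finite norm by \eqref{eq:mass}. Applying Step~1 to them, we extend \(\exp_p\) to a map \(F_p\colon B_p\to\C^N\) with \(|F_p(w)-p|\le C|w|\). For \(\delta\) small, independently of \(p\), the image lies in a fixed compact subset of \(\mathbb B\). The analytic set \(F_p^{-1}(U)\) contains a neighbourhood of \(0\), so it is all of \(B_p\).

\emph{Step 3: tensors with a prescribed value.}
Let \(q\in U^\circ\), and let \(e\) be a unit vector in \(T_q\) or in \(T_q^*\). We claim that for each \(k\ge1\) there is a holomorphic tensor field \(\tau\) on \(U^\circ\) with
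\begin{equation}\label{eq:peak}
 \tau(q)=e^{\otimes k},
 \qquad
 \|\tau\|\le C_{q,e}\,C_2^k.
\end{equation}
Here \(C_{q,e}\) is independent of \(k\), and \(C_2\) is independent of \(k\), \(q\) and \(e\).

Extend \(e\) holomorphically near \(q\). Choose a cutoff function \(\kappa\), equal to \(1\) near \(q\), on whose support \(|e|\le2\). Apply Lemma~\ref{lem:hormander} with
\[
 \alpha=\bar\partial\kappa\otimes e^{\otimes k},
 \qquad
 \Phi=n\log|\cdot-q|^2_{\C^N}.
\]
The solution \(\sigma\) is holomorphic near \(q\), and it vanishes at \(q\) because \(e^{-\Phi}\) is not integrable there. Since \(\Phi\) is bounded above, \(\tau=\kappa e^{\otimes k}-\sigma\) satisfies \eqref{eq:peak}.

\emph{Step 4: the metric estimate.}
Let \(p\in V^\circ\) and \(w\in B_p\setminus F_p^{-1}(Z)\). Set \(q=F_p(w)\) and \(L=dF_p(w)\colon T_p\to T_q\). For holomorphic \(\tau\) of finite norm we have
\[
 \tilde\tau_p(w)=(L^*)^{\otimes k}\tau(q)\quad\text{if }E=(T^*)^{\otimes k},
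 \qquad
 L^{\otimes k}\tilde\tau_p(w)=\tau(q)\quad\text{if }E=T^{\otimes k}.
\]
Indeed, these identities are holomorphic in \(w\), they hold near \(0\), and \(B_p\setminus F_p^{-1}(Z)\) is connected.

Let \(\xi\in T_q^*\) be a unit covector. Choose \(\tau\) as in \eqref{eq:peak} with \(e=\xi\). The first identity and \eqref{eq:lift} give
\[
 |L^*\xi|^k\le2C_1C_{q,\xi}\,(C_1C_2)^k.
\]
Next choose \(\tau\) as in \eqref{eq:peak}, with \(e\in T_q\) the unit vector such that \(\xi(e)=1\). The second identity gives
\[
 1=\bigl\langle(L^*\xi)^{\otimes k},\tilde\tau_p(w)\bigr\rangle
 \le2C_1C_{q,e}\,(C_1C_2)^k\,|L^*\xi|^k.
\]
Take \(k\)-th roots and let \(k\to\infty\). The constants that depend on \(q\) disappear, and
\[
 (C_1C_2)^{-1}\le|L^*\xi|\le C_1C_2.
\]
This is \eqref{eq:bilipschitz} with \(\Lambda=(C_1C_2)^2\).
\end{proof}

\section{Curvature and quotient singularities}\label{sec:quotient}

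\begin{theorem}[Orbifold charts]\label{thm:main}
Let \(X\) be a normal complex space, let \(g\) be a tame K\"ahler metric on \(X\setminus Z\), and let \(x\in X\). Suppose that the cone angle along each \(D_i\) through \(x\) has the form \(2\pi/m_i\), with \(m_i\) a positive integer; this is vacuous if \(Z\) has codimension at least two. Then there are a finite group \(G\subset U(n)\) and an isomorphism of germs
\[
 (X,x)\cong(\C^n/G,0)
\]
such that the quotient map \(F\colon(\C^n,0)\to(X,x)\) has the following properties.
\begin{enumerate}
\item[(i)] \(F\) is unramified over \(X\setminus Z\) and has ramification order \(m_i\) over \(D_i\).
\item[(ii)] \(F^*g\sim g_\Euc\).
\item[(iii)] If the curvature is bounded near \(x\), then \(F^*g\) extends to a K\"ahler metric of class \(W^{2,p}\) for all \(p<\infty\), hence of class \(C^{1,\alpha}\) for all \(\alpha<1\). If in addition \(g\) is Einstein, the extension is smooth.
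\end{enumerate}
\end{theorem}

Choose \(U\) so small that \eqref{eq:standard} holds, and let \(B\subset\C^n\) be the ball of radius \(\delta\) given by Proposition~\ref{prop:charts}.

\begin{lemma}[A finite chart centred at \(x\)]\label{lem:finite}
There is a holomorphic map \(F\colon B\to U\) with \(F(0)=x\) such that \(0\) is an isolated point of \(F^{-1}(x)\) and
\[
 \Lambda^{-1}g_\Euc\le F^*g\le\Lambda g_\Euc
 \qquad\text{on }B\setminus F^{-1}(Z).
\]
\end{lemma}

\begin{proof}
Let \(M\) be the upper limit of \(\psi(p)\) as \(p\to x\) in \(U^\circ\). It is finite. Choose points \(p_j\to x\) in \(V^\circ\) with \(\psi(p_j)\to M\). Identify \(B_{p_j}\) with \(B\) by a unitary frame, and write \(F_j=F_{p_j}\). By Montel's theorem, a subsequence converges locally uniformly to a map \(F\colon B\to U\) with \(F(0)=x\). The estimate \eqref{eq:bilipschitz} passes to the limit at every point outside \(F^{-1}(Z)\). It remains to show that the limit does not collapse.

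Since \(\theta\ge\omega\), \eqref{eq:bilipschitz} shows that
\[
 u_j=\psi\circ F_j-\Lambda^{-1}|w|^2
\]
is psh on \(B\setminus F_j^{-1}(Z)\). These functions are uniformly bounded, so they extend to psh functions on \(B\). The upper semicontinuous regularization \(u\) of \(\limsup_ju_j\) is psh, and
\[
 u(0)\ge\lim_j\psi(p_j)=M.
\]

Let \(w\in F^{-1}(x)\) and \(\eps>0\). For large \(j\), the map \(F_j\) sends a fixed neighbourhood of \(w\) into a neighbourhood of \(x\) on which \(\psi<M+\eps\). Hence
\[
 u(w)\le M-\Lambda^{-1}|w|^2\le u(0)-\Lambda^{-1}|w|^2
 \qquad\text{for all }w\in F^{-1}(x).
\]
If \(F^{-1}(x)\) had positive dimension at \(0\), it would contain a nonconstant holomorphic disc centred at \(0\). The restriction of \(u\) to this disc would be subharmonic with a strict local maximum at the centre, which is impossible.
\end{proof}

\begin{lemma}[The chart is a quotient map]\label{lem:galois}
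The germ \(F\colon(\C^n,0)\to(X,x)\) has ramification order \(m_i\) over \(D_i\). It is the quotient map of a finite group of automorphisms of \((\C^n,0)\).
\end{lemma}

\begin{proof}
The germ \((X,x)\) is irreducible of dimension \(n\), and \(0\) is isolated in its fibre. So there are connected neighbourhoods \(W\Subset B\) of \(0\) and \(V_1\) of \(x\) such that \(F\colon W\to V_1\) is finite, proper and surjective, and \(F^{-1}(x)\cap\overline W=\{0\}\). Let \(d\) be its degree. By the metric estimate, \(F\) is a covering over \(V_1^\circ\).

Over a small polydisc about a general point of \(D_i\), each connected component of \(W\) is a normal finite cover branched at most along \(\{z=0\}\). It therefore has coordinates in which \(F(\zeta,y)=(\zeta^e,y)\). By \eqref{eq:cone},
\[
 F^*g\sim|\zeta|^{2e/m_i-2}|d\zeta|^2+\sum_a|dy^a|^2.
\]
Since \(F^*g\sim g_\Euc\), we get \(e=m_i\) on every component.

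Consequently, at each point of \(W\setminus F^{-1}(S)\) there are exactly \(d\) germs of holomorphic maps \(\gamma\) into \(W\) with \(F\circ\gamma=F\). They are local biholomorphisms, and they form a covering space of \(W\setminus F^{-1}(S)\).

Let \(W_1\subset W\) be a ball centred at \(0\). The set \(F^{-1}(S)\) has codimension at least two, so \(W_1\setminus F^{-1}(S)\) is simply connected. The germs thus continue to \(d\) maps on this set, and these extend holomorphically to \(W_1\). Each extension satisfies \(F\circ\gamma=F\), so it fixes \(0\). Its Jacobian has no zeros outside a set of codimension two, so it has no zeros at all.

The germs of these maps at \(0\) form a group \(G\) of order \(d\). The induced map \((\C^n,0)/G\to(X,x)\) is finite of degree one. It is an isomorphism because \(X\) is normal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Cartan's linearization, we may assume that \(G\subset U(n)\). Lemmas~\ref{lem:finite} and~\ref{lem:galois} give (i) and (ii) for the enlarged set \(Z\). By continuity, (ii) then holds over the complement of the original set \(Z\), so \(F\) is unramified there too.

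The first assertion of (iii) is Lemma~\ref{lem:christoffel}, applied to \(F^*g\). Suppose also that \(\Ric=\lambda\omega\), and write \(F^*\omega=\ddb\varphi\) with \(\varphi\in C^{2,\alpha}\). The continuous function \(\log\det(\varphi_{j\bar k})+\lambda\varphi\) is pluriharmonic outside an analytic set, hence everywhere. Schauder estimates show that \(\varphi\) is smooth.
\end{proof}

\begin{corollary}[Characterization of quotient singularities]\label{cor:characterization}
For a point \(x\) of a normal complex space, the following are equivalent.
\begin{enumerate}
\item[(a)] \((X,x)\) is a quotient singularity.
\item[(b)] For some neighbourhood \(U\) of \(x\), there is a K\"ahler metric on \(U_\reg\) with bounded potentials and bounded curvature.
\item[(c)] For some neighbourhood \(U\) of \(x\), there is a K\"ahler metric on \(U_\reg\) with bounded potentials and bounded Ricci potentials, whose bisectional curvature is bounded above, or bounded below, or satisfies \eqref{eq:one-sided}.
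\end{enumerate}
Every metric as in \textup{(b)} or \textup{(c)} is uniformly equivalent near \(x\) to the flat orbifold metric.
\end{corollary}

\begin{proof}
Take \(Z\) to be the singular locus, so that (T2) is empty. A metric as in (b) or (c) is tame by Proposition~\ref{prop:criteria}, and Theorem~\ref{thm:main} applies. Conversely, a quotient singularity can be written as \(\C^n/G\) with \(G\) free of reflections \cite{Prill}. The flat metric then satisfies (b) and (c).
\end{proof}

\begin{corollary}[K\"ahler--Einstein metrics]\label{cor:KE}
Let \(g\) be a singular K\"ahler--Einstein metric on a compact K\"ahler space \(X\) with log terminal singularities. If \(x\) is a quotient singularity, the curvature of \(g\) is bounded near \(x\). At every other singular point, the bisectional curvature is unbounded both above and below.
\end{corollary}

\begin{proof}
The metric has bounded potentials, and so does its Ricci form \(\lambda\omega\). The second assertion therefore follows from Corollary~\ref{cor:characterization}. The first is known: \(g\) is a smooth orbifold metric on the locus of quotient singularities, by Li--Tian \cite{LiTian} and Guenancia--Pan--P\u aun \cite[Corollary~B and Remark~1.1]{GPP}.
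\end{proof}

The next statement combines Theorem~\ref{thm:main} with the orbifold version of Mori's theorem, due to Li--Zhou \cite{LZ}: a compact complex orbifold with ample orbifold tangent bundle is a finite quotient of a weighted projective space.

\begin{corollary}[Positive curvature]\label{cor:frankel}
Let \(X\) be a compact normal complex space. Suppose that \(X_\reg\) carries a K\"ahler metric with bounded potentials whose bisectional curvature lies between two positive constants. Then \(X\) is a finite quotient of a weighted projective space.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, \(X\) is an orbifold and \(g\) is an orbifold metric of class \(W^{2,p}\). Let \(\mathbb P\) be the orbifold of lines in \(T^*X\). Then \(g\) induces a \(W^{2,p}\) metric on \(\mathcal O_{\mathbb P}(1)\). Its curvature is the Fubini--Study form in the vertical directions and is uniformly positive in the horizontal ones. The horizontal distribution is continuous, because the Christoffel symbols are. Hence the local weights are continuous and strictly psh.

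Apply Richberg's smoothing theorem \cite{Richberg} and Grauert's criterion \cite{Grauert} to a power of \(\mathcal O_{\mathbb P}(1)\) on the underlying complex space. They show that \(\mathcal O_{\mathbb P}(1)\) is ample, and \cite{LZ} applies.
\end{proof}

\subsection{Holomorphic splitting}

Along a smooth divisor, Proposition~\ref{prop:cone} lets us recover the splitting theorem of \cite{dBgrowth} without assuming an expansion, or even that the metric is conical. The splitting is the residue of the Levi-Civita connection, as it is for flat cone metrics in \cite{dBchsc}.

\begin{proposition}\label{prop:splitting}
Let \(D\) be a connected smooth divisor in a complex manifold \(X\). Let \(g\) be a K\"ahler metric on \(X\setminus D\) which has bounded potentials and locally bounded curvature, and which locally dominates a smooth Hermitian metric. Then \(g\) has a constant cone angle \(2\pi\beta\in(0,2\pi]\) along \(D\). If \(1/2<\beta<1\), then \eqref{eq:normal-sequence} splits holomorphically.
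\end{proposition}

\begin{proof}
Every point of \(D\) is general, so the first assertion is Proposition~\ref{prop:cone}. Let \(1/2<\beta<1\) and \(\rho=|z|\). Let \(e\) be either \(\partial_{y^a}\) or \(z^{1-\beta}\partial_z\); the latter is defined up to a constant phase. By \eqref{eq:cone} and \eqref{eq:bochner}, \(|e|^2+C\varphi\) is bounded and psh. The Chern--Levine--Nirenberg inequality then shows that \(|\nabla e|^2\omega^n\) is locally integrable. In terms of Lebesgue measure, this gives
\begin{equation}\label{eq:L2}
 \Gamma^k_{ia},\qquad\Gamma^1_{11}+\frac{1-\beta}{z},\qquad\rho^{1-\beta}\,\Gamma^a_{11}\quad\in L^2_\loc.
\end{equation}

Set \(\nu^k_{ij}=z\Gamma^k_{ij}\). Then \(\nu\in L^2_\loc\), and the curvature bound gives
\[
 |\partial_{\bar z}\nu|\le C\rho^{3\beta-2},
 \qquad
 |\partial_{\bar y^a}\nu|\le C\rho^{2\beta-1}.
\]
As \(3\beta-2>-1/2\), the derivative \(\partial_{\bar z}\nu\) is bounded in \(L^4\) on the discs where \(y\) is constant. The Cauchy--Pompeiu formula for \(\nu\) holds on each such disc on which \(\nu\in L^2\), and hence, by continuity in \(y\), on all of them. So \(\nu\) is H\"older continuous in \(z\), uniformly in \(y\), and converges uniformly as \(z\to0\). The limit is holomorphic in \(y\), because \(\rho^{2\beta-1}\to0\).

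Since \(1/z\notin L^2_\loc\), \eqref{eq:L2} forces \(\nu^k_{ia}=0\) and \(\nu^1_{11}=\beta-1\) on \(D\). Thus
\[
 \nu|_D=(\beta-1)\,dz\otimes dz\otimes\ell,
\]
where \(\ell\) is a holomorphic vector field along \(D\) with \(dz(\ell)=1\). Under a change of adapted coordinates, \(\Gamma\) transforms as a tensor up to terms that are holomorphic across \(D\). The line spanned by \(\ell\) is therefore well defined, and it is a holomorphic complement of \(TD\).
\end{proof}

\subsection{Remarks}

\begin{remark}
Three constructions, available on every normal germ, show that the hypotheses are needed.
\begin{itemize}
\item A K\"ahler metric on a resolution has bounded curvature. So the bound on the potentials cannot be dropped.
\item The pullback of \(g_\Euc\) under a finite map to \(\C^n\) is flat off the ramification locus and has a bounded potential. So (T2) cannot be dropped.
\item The metric induced by an embedding in \(\C^N\) has a bounded potential and nonpositive bisectional curvature. So an upper bound is not enough without the hypothesis on the Ricci potentials.
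\end{itemize}
\end{remark}

\begin{remark}
Two questions remain open here. We do not know whether a lower bound on the bisectional curvature forces quotient singularities without any hypothesis on the Ricci potentials. Also, at a point where \eqref{eq:standard} fails and \((X,\Delta_g)\) is not a normal crossing pair, we obtain only parts (i) and (iii) of Proposition~\ref{prop:unique}, and no local model.
\end{remark}

\begin{remark}
Hallgren--Sz\'ekelyhidi \cite[Question~1.1]{HS} ask whether a normal space is log terminal if its regular locus carries a K\"ahler--Einstein metric with bounded potentials. Corollary~\ref{cor:characterization} gives a stronger conclusion when the bisectional curvature is bounded from one side. The constancy of the angle in Proposition~\ref{prop:cone} may be compared with \cite{dBvarying}, where it is derived from an \(L^2\) bound on the Ricci curvature for metrics with prescribed conical asymptotics.
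\end{remark}

\begin{remark}
For Hermitian vector bundles over the disc, curvature dominated by the Laplacian of a bounded function was studied by Berndtsson--Rosay \cite{BR}; condition (T1) is of the same kind. Step~3 of Proposition~\ref{prop:charts} is the usual construction of peak sections, as in \cite{Tian}. It is used here only up to exponential errors, so it needs no uniform control of the geometry near \(Z\).
\end{remark}

\section*{AI declaration}
This paper was produced by an AI system, taking \cite{dBgrowth} as its starting point.

\end{document}
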